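\documentclass[letterpaper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\Mp}{\mathrm{M}^+}
\newcommand{\Mm}{\mathrm{M}^-}
\newcommand{\Lst}{\mathcal{L}_{\mathrm{st}}}
\newcommand{\Cs}{\mathcal{C}^s}
\newcommand{\ds}{\partial_\theta^\sigma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Regularity results for nonconvex nonlocal equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

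\begin{document}
\maketitle

\begin{abstract}
We prove that solutions of nonlocal Isaacs equations with stable kernels of order $\sigma\in[1,2)$ in two dimensions are $C^{\sigma+\alpha}$, and therefore classical, with no convexity assumption and for arbitrary ellipticity constants. The estimates are uniform as $\sigma\to2$, so they extend Nirenberg's theorem to integro-differential equations. We also show that the result is false in dimensions eight and higher, for every $\sigma\in(1,2)$.
\end{abstract}

\section{Introduction}

A viscosity solution of a uniformly elliptic equation $F(D^2u)=0$ is always $C^{1,\alpha}$, and there are two general theorems which say that it is classical. The theorem of Evans and Krylov applies when $F$ is convex or concave (see \cite{CC}). The theorem of Nirenberg \cite{Ni} applies to every $F$ in two dimensions. Caffarelli and Silvestre carried the $C^{1,\alpha}$ theory over to nonlocal equations in \cite{CS1,CS2}, and the Evans--Krylov theorem in \cite{CS3}. In this paper we prove a nonlocal version of Nirenberg's theorem.

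Our model is the Isaacs equation studied in \cite{CS2},
\begin{equation}\label{e:model}
\inf_{i}\sup_{j}\left((2-\sigma)\int_{\R^n}\delta u(x,y)\frac{a_{ij}(x,y)}{|y|^{n+\sigma}}\dd y+f_{ij}(x)\right)=0\qquad\text{in }\Omega .
\end{equation}
Here $\delta u(x,y)=u(x+y)+u(x-y)-2u(x)$, the indexes run over arbitrary sets, and $a_{ij}$ is even in $y$. Suppose that $0<\lambda\le a_{ij}\le\Lambda$, that $|\nabla_ya_{ij}|\le C|y|^{-1}$, and that the data are H\"older continuous in $x$. For $\sigma>1$, it is shown in \cite{CS2} that $u\in C^{1,\eps}$, where $\eps$ is a small number that depends on the ellipticity constants. Unless $\sigma<1+\eps$, this is not enough for the integrals in \eqref{e:model} to converge. In the last section of this paper we obtain the following results.
\begin{itemize}
\item If $n=2$ and the functions $a_{ij}$ are homogeneous of degree zero in $y$, then every bounded solution is $C^{\sigma+\alpha}$ in $\Omega$ for some $\alpha>0$. Instead of homogeneity, it is enough that $a_{ij}(x,t\theta)$ has a uniform limit as $t\to0$. The Dirichlet problem then has at most one viscosity solution.
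\item If $n=2$, $L_1,\dots,L_m$ have smooth positive homogeneous kernels of order $\sigma$, and $G$ is any smooth function with $\lambda\le\partial_lG\le\Lambda$, then the bounded solutions of $G(L_1u,\dots,L_mu)=0$ are $C^\infty$.
\item If $n\ge8$ and $1<\beta<\sigma<2$, there is a translation invariant equation \eqref{e:model} with smooth homogeneous kernels that has a solution which is no better than $C^\beta$.
\end{itemize}

Classical regularity was known for concave equations \cite{CS3}, also with rough kernels or variable coefficients (Serra \cite{Se}, Jin and Xiong \cite{JX}). Without concavity, the results we are aware of need some quantity to be small. It may be the distance from the operator to the fractional Laplacian \cite[Theorem 6.5]{CS2}, or the solution itself \cite{Yu}. It may also be $(\sigma-1)^+$, in which case the $C^{1,\eps}$ theory suffices (see \cite{CS1,Kr,FR}). Here we make no assumption of this kind.

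Operators with homogeneous kernels generate the symmetric stable processes, and they are called \emph{stable}. Like second order operators, each one of them is invariant under dilations. They are also the class in which Ros-Oton and Serra \cite{RS1} obtained fine boundary regularity. A stable operator is an average, with respect to a measure $\mu$ on the unit sphere, of the one dimensional operators
\begin{equation}\label{e:directional}
\ds u(x)=(2-\sigma)\int_0^\infty\frac{\delta u(x,t\theta)}{t^{1+\sigma}}\dd t .
\end{equation}
The function $\theta\mapsto\ds u(x)$ plays the role of the Hessian. We allow $\mu$ to be singular. For example, it may consist of two point masses.

The \textbf{main result} of this paper is Theorem \ref{t:main}. It concerns Isaacs equations in $B_1\subset\R^2$ with H\"older continuous coefficients, whose linear operators are uniformly elliptic and stable, or close to such operators. It says that viscosity solutions satisfy
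\[
\norm{u}_{C^{\sigma+\alpha}(B_{1/2})}\le C\big(\norm{u}_{C^\alpha(\R^2)}+N\big)\qquad\text{for }0<\alpha<c_0\frac{\lambda}{\Lambda}.
\]
Here $N$ is the size of the terms $f_{ij}$ in $C^\alpha$, $c_0$ is an absolute constant, and the norm on the left is the H\"older--Zygmund norm. The constant $C$ does not depend on $\sigma\in[1,2)$.

The usual reasons why the plane is special seem to disappear for nonlocal equations. Solutions may have strict local maxima, so we cannot argue with the topology of level sets. The function $\theta\mapsto\ds u(x)$ ranges over an infinite dimensional space, so there is no determinant. What we use instead is that all the nonconstant Fourier coefficients of $|\sin\psi|^\sigma$ have the same sign. If $S$ is the Beurling transform, $\theta$ is seen as a complex number, and $f$ is the average of $\ds w$ over all directions, this fact gives
\begin{equation}\label{e:identity}
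\ds w=f-\sum_{k\ge1}(-1)^kp_k\re\big(\theta^{2k}S^kf\big),\qquad p_k>0,\qquad\sum_{k\ge1}p_k=1 .
\end{equation}
Every $S^k$ is an isometry of $L^2$. Thus the series has $L^2$ norm at most $\norm{f}_{L^2}$, even if we choose a different $\theta$ at each point. Any amount of ellipticity makes the inequality strict. This leads to a H\"older estimate for equations with measurable coefficients whose exponent is larger than $\sigma-1$, however large $\Lambda/\lambda$ is. We apply it to increments of $u$ and gain one more derivative.

For $\sigma=2$ the series has only one term, and this is a classical argument. The comparison with the Laplacian in $L^2$ goes back to Cordes \cite{Co} and Talenti \cite{Ta}. The passage to an exponent $p>2$ is due to Bojarski \cite{Bo} and Campanato \cite{Ca}; see also \cite{AIM}. For nonlocal equations with measurable coefficients, estimates in terms of integral norms of the right hand side were obtained by Guillen and Schwab \cite{GS} for homogeneous kernels that are quadratic in $y/|y|$. A counterexample for general kernels is given in \cite{JXu}. Our singular solution follows the second order examples of Nadirashvili, Tkachev and Vl\u adu\c t \cite{NV1,NV2,NTV}; see also \cite{Chu}. We make no claim for kernels that are far from homogeneous at small scales, and we do not decide the dimensions $3\le n\le7$.

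Section \ref{s:prelim} contains the definitions. In section \ref{s:linear} we prove \eqref{e:identity} and the linear estimates. This is the only place where the dimension matters. In section \ref{s:apriori} we prove the nonlinear estimate for solutions that are already regular. We do not have a comparison principle for viscosity solutions at our disposal, so in section \ref{s:approx} we approximate a given viscosity solution by regular ones directly. The main theorem follows in section \ref{s:main}, and section \ref{s:applications} contains the results listed above.

\section{Preliminaries: stable operators, Isaacs equations and function spaces}\label{s:prelim}

Except in subsection \ref{s:example}, we work in $\R^2$ and $1\le\sigma<2$. We fix $0<2\lambda\le\Lambda$ and $0<\alpha\le1/8$, and we write
\[ s=\sigma+\alpha. \]
Unless we say otherwise, $C$ depends only on $\lambda$, $\Lambda$ and $\alpha$. We also fix a smooth function $0\le\zeta\le1$, supported in $B_{3/4}$, with $\zeta=1$ in $B_{1/2}$. Norms are taken in $\R^2$ when no domain is indicated.

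\begin{defn}\label{d:stable}
The class $\Lst$ consists of the operators $Lu=\int_{S^1}\ds u\dd\mu(\theta)$, where $\mu$ is a nonnegative measure such that
\[
\mu(S^1)\le\Lambda\qquad\text{and}\qquad\int_{S^1}(\theta\cdot e)^2\dd\mu(\theta)\ge\lambda\quad\text{for all }e\in S^1 .
\]
We write $\Mp u=\sup_{L\in\Lst}Lu$ and $\Mm u=\inf_{L\in\Lst}Lu$.
\end{defn}

The symbol of $\ds$ is $-\kappa_\sigma|\xi\cdot\theta|^\sigma$, where $\kappa_\sigma=2(2-\sigma)\int_0^\infty(1-\cos t)t^{-1-\sigma}\dd t$ stays between two positive absolute constants. We denote by $\bar L$ the average of $\ds$ over $S^1$. It equals $-(-\Delta)^{\sigma/2}$ times a factor that is also bounded above and below. Note that $\Lambda\bar L\in\Lst$.

To include kernels that are only approximately homogeneous, we measure the size of an operator at all small scales. The idea comes from \cite[Definition 5.1]{CS2}.

\begin{defn}
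If $Lu(x)=\int\delta u(x,y)\dd\nu(y)$ for a signed Radon measure $\nu$ on $\R^2\setminus\{0\}$, we set
\[
\norm{L}_\sigma=\sup_{0<r\le1}r^\sigma\int\min\big(1,|y|^2/r^2\big)\dd|\nu|(y).
\]
\end{defn}

Every $L\in\Lst$ has $\norm{L}_\sigma\le2\Lambda$. Our nonlinear operators have the form
\begin{equation}\label{e:I}
\I(u,x)=\inf_i\sup_j\big(L_{ij}^xu(x)+f_{ij}(x)\big),
\end{equation}
where, for each $i$, $j$ and $x$, $L_{ij}^x$ is the translation invariant operator given by a nonnegative measure $\nu_{ij}^x$.

\begin{assumption}\label{a:main}
For some constants $\eta\in(0,1]$, $A\geq 0$ and $N\geq 0$, the following holds for all $i$, $j$, $x$ and $x'$.
\begin{itemize}
\item There is an $L\in\Lst$, depending on $i$, $j$ and $x$, with $\|L_{ij}^x-L\|_\sigma\le\eta$.
\item $\|L_{ij}^x-L_{ij}^{x'}\|_\sigma\le A|x-x'|^\alpha$.
\item $|f_{ij}(x)-f_{ij}(x')|\le N|x-x'|^\alpha$ and $|\I(0,x)|\le N$.
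\item $\nu_{ij}^x(\R^2\setminus B_R)\to0$ as $R\to\infty$, uniformly in $i$, $j$ and $x$.
\end{itemize}
\end{assumption}

The last condition is used only qualitatively. We take the coefficients to be defined for all $x\in\R^2$. If they are given in a closed ball, we extend them by composing with the nearest point projection. A right hand side in $C^\alpha$ can be absorbed into $f_{ij}$.

Suppose that $\I(u,x)=0$ and $0<r\le1$. Then $u(x_0+r\,\cdot)$ solves the equation with measures $E\mapsto r^\sigma\nu_{ij}^{x_0+rx}(rE)$ and free terms $r^\sigma f_{ij}(x_0+rx)$. This equation satisfies Assumption \ref{a:main} with the same constants. Dividing $u$ by a positive constant only divides $N$ by that constant.

\begin{defn}\label{d:viscosity}
A bounded Borel function $u$, continuous in an open set $\Omega$, is a viscosity solution of $\I(u,x)=0$ in $\Omega$ if the following holds. Whenever $\varphi$ is a bounded Borel function that is $C^2$ near $x\in\Omega$, and $u-\varphi$ has a global maximum (minimum) at $x$, we have $\I(\varphi,x)\ge0$ (respectively $\I(\varphi,x)\le0$).
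\end{defn}

This is the notion used in \cite{CS1,CS2}, written with global test functions.

The exponent $s$ crosses the value $2$ as $\sigma$ varies, so it is convenient to measure regularity with third differences. Let $D_hu(x)=u(x+h)-u(x)$, and
\[
[u]_{s;\Omega}=\sup_{x\in\Omega,\ h\ne0}\frac{|D_h^3u(x)|}{|h|^s},\qquad\norm{u}_{\Cs}=\norm{u}_{L^\infty}+[u]_{s;\R^2}.
\]
The continuous functions for which this norm is finite form the H\"older--Zygmund space $\Cs$. For $s\ne2$ it is the usual H\"older space $C^s(\R^2)$, and the two norms are uniformly equivalent while $s$ stays away from the integers. We need two lemmas about these spaces. We prove them in the appendix, to make it clear that the constants do not depend on $\sigma$.

\begin{lemma}\label{l:calculus}
\begin{enumerate}
\item[(a)] If $u$ is bounded, and continuous in $B_1$, then $\norm{\zeta u}_{\Cs}\le C(\norm{u}_{L^\infty}+[u]_{s;B_1})$.
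\item[(b)] If $u\in\Cs$, then $\norm{u}_{C^{1,\alpha}}\le C\norm{u}_{\Cs}$ and $|\delta(D_hu)(x,y)|\le C\norm{u}_{\Cs}|h||y|^{s-1}$.
\item[(c)] If $u\in\Cs$ and $\norm{L}_\sigma\le1$, then the integral $Lu$ converges absolutely, and for every $\eps>0$,
\[
\norm{Lu}_{C^\alpha}\le C\norm{u}_{\Cs},\qquad\norm{Lu}_{L^\infty}+\norm{u}_{C^\alpha}\le\eps\norm{u}_{\Cs}+C_\eps\norm{u}_{L^\infty}.
\]
\item[(d)] If $w\in\Cs$ has compact support and $2<p<\infty$, then $|\delta w(x,y)|\le C_p|y|^{\sigma-2/p}\|\bar Lw\|_{L^p}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:cutoff}
Let $v\in\Cs$ satisfy $|\delta v(x,y)|\le H|y|^{s-1}$ for all $x$ and $y$. Then there is an affine function $\ell$ such that $w=\zeta(v-\ell)$ satisfies
\[
|w|\le CH\qquad\text{and}\qquad|\ds w-\zeta\,\ds v|\le CH\qquad\text{in }\R^2,\text{ for all }\theta\in S^1 .
\]
\end{lemma}

\begin{remark}\label{r:convergence}
Let $u_k$ be a bounded sequence in $\Cs$. If $u_k\to u$ uniformly, then $\I(u_k,\cdot)\to\I(u,\cdot)$ uniformly, by Lemma \ref{l:calculus}(c). If the convergence is only locally uniform, we still have $\I(u_k,x)\to\I(u,x)$ for every $x$. To see this, we apply (c) to the product of $u_k-u$ with a wide cutoff function, and use the last condition in Assumption \ref{a:main} for the remainder.
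\end{remark}

\section{Linear equations with measurable coefficients}\label{s:linear}

In this section we study functions that satisfy the two inequalities $\Mp w\ge-g$ and $\Mm w\le g$. Since $\Lst$ is convex, these say that
\begin{equation}\label{e:measurable}
\inf_{L\in\Lst}|Lw(x)|\le g(x).
\end{equation}
In other words, $w$ solves a linear equation whose operator changes arbitrarily from point to point. We start with the Fourier series on which everything rests.

\begin{lemma}\label{l:fourier}
There are positive numbers $b_0$ and $p_k$ such that
\[
|\sin\psi|^\sigma=b_0\Big(1-\sum_{k\ge1}p_k\cos2k\psi\Big),\qquad\sum_{k\ge1}p_k=1,\qquad p_1\ge\frac23,\qquad p_k\le\frac1{k^2}.
\]
\end{lemma}

\begin{proof}
Let $b_k=\frac1\pi\int_0^\pi\sin^\sigma\psi\,\cos2k\psi\dd\psi$ and $p_k=-2b_k/b_0$. The derivative of $2\sin^{\sigma+1}\psi\,\cos(2k+1)\psi$ is
\[
\sin^\sigma\psi\,\big((\sigma-2k)\cos2k\psi+(\sigma+2k+2)\cos(2k+2)\psi\big),
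\]
and its integral over $(0,\pi)$ vanishes. Hence $(2k+2+\sigma)b_{k+1}=(2k-\sigma)b_k$ for $k\ge0$, which gives
\[
p_1=\frac{2\sigma}{2+\sigma}\in\Big[\frac23,1\Big),\qquad0<\frac{p_{k+1}}{p_k}=\frac{2k-\sigma}{2k+2+\sigma}\le\frac{2k-1}{2k+3}\quad\text{for }k\ge1 .
\]
By induction, $0<p_k\le3/(4k^2-1)\le k^{-2}$. So the Fourier series converges uniformly. Evaluating it at $\psi=0$ we get $\sum p_k=1$.
\end{proof}

We identify $\R^2$ with $\mathbb C$. The Beurling transform $S$ is the Fourier multiplier with symbol $\bar\xi/\xi$. Its powers are isometries of $L^2(\R^2;\mathbb C)$. The derivatives of order $l\le2$ of $(\bar\xi/\xi)^k$ are bounded by a constant times $k^l|\xi|^{-l}$. By Mikhlin's theorem, the norm of $S^k$ in $L^4$ is then at most $C_0k^2$, for an absolute constant $C_0\ge1$. The Riesz--Thorin theorem gives
\begin{equation}\label{e:beurling}
\|S^kf\|_{L^p}\le(C_0k^2)^{\vartheta}\norm{f}_{L^p},\qquad\vartheta=2\Big(1-\frac2p\Big),\quad2\le p\le4 .
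\end{equation}

\begin{thm}\label{t:Lp}
There is an absolute constant $c_0\in(0,1/8]$ with the following property. Let $0\le1-2/p\le c_0\lambda/\Lambda$. If $w\in\Cs$ has compact support and satisfies \eqref{e:measurable} in $\R^2$, then
\[
\|\bar Lw\|_{L^p}\le\frac{\Lambda}{2\lambda^2}\norm{g}_{L^p}.
\]
\end{thm}

\begin{proof}
Let $f=\bar Lw$. This function is real, bounded, and $O(|x|^{-2-\sigma})$ at infinity, so it belongs to $L^2\cap L^p$. Write $\xi=|\xi|e^{i\phi}$ and $\theta=e^{i\tau}$. Lemma \ref{l:fourier} with $\psi=\phi-\tau+\pi/2$ gives
\[
|\xi\cdot\theta|^\sigma=b_0|\xi|^\sigma\Big(1-\sum_{k\ge1}(-1)^kp_k\cos2k(\phi-\tau)\Big).
\]
The symbol of $\bar L$ is $-\kappa_\sigma b_0|\xi|^\sigma$. The operator $\theta^{2k}S^k$ has the even symbol $e^{-2ik(\phi-\tau)}$. So, on real functions, $f\mapsto\re(\theta^{2k}S^kf)$ has the symbol $\cos2k(\phi-\tau)$. This proves \eqref{e:identity} as an identity in $L^2$, for each fixed $\theta$.

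For almost every $x$, we have $\sum p_k|S^kf(x)|<\infty$, and \eqref{e:identity} holds for a countable dense set of directions. At such a point both sides are continuous in $\theta$, so it holds for all $\theta$. We can therefore integrate it against the measure $\mu$ of any $L\in\Lst$.

Let $m=\mu(S^1)$. From $2(\theta\cdot e)^2=1+\re(\bar e^2\theta^2)$ and Definition \ref{d:stable} we see that $m\ge2\lambda$ and
\[
\Big|\int\theta^2\dd\mu\Big|\le m-2\lambda\le\Big(1-\frac{2\lambda}\Lambda\Big)m .
\]
For $k\ge2$ we just use $|\int\theta^{2k}\dd\mu|\le m$. We obtain
\[
\Big|\frac{Lw(x)}m-f(x)\Big|\le Tf(x):=\Big(1-\frac{2\lambda}\Lambda\Big)p_1|Sf(x)|+\sum_{k\ge2}p_k|S^kf(x)| .
\]
Neither the right hand side nor the exceptional set depends on $L$. Hence
\begin{equation}\label{e:pointwise}
|f|\le Tf+\frac g{2\lambda}\qquad\text{almost everywhere.}
\end{equation}

For $t\ge1$ and $0\le\vartheta\le1/4$, convexity in $\vartheta$ gives $t^\vartheta\le1+4\vartheta t^{1/4}$. By \eqref{e:beurling} and Lemma \ref{l:fourier},
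\[
\norm{Tf}_{L^p}\le\Big(\sum_{k\ge1}p_k(C_0k^2)^\vartheta-\frac{4\lambda}{3\Lambda}\Big)\norm{f}_{L^p}\le\Big(1+4\vartheta C_0^{1/4}\sum_{k\ge1}k^{-3/2}-\frac{4\lambda}{3\Lambda}\Big)\norm{f}_{L^p}.
\]
Since $\vartheta\le2c_0\lambda/\Lambda$, the last factor is at most $1-\lambda/\Lambda$ if $c_0$ is small. We finish by taking $L^p$ norms in \eqref{e:pointwise}.
\end{proof}

From now on we set
\[
\bar\alpha=c_0\frac\lambda\Lambda,
\]
and we assume that $\alpha<\bar\alpha$. The next lemma is the local form of Theorem \ref{t:Lp} that we will use. The point is that the exponent in its conclusion is larger than the exponent $s-1$ in its hypothesis.

\begin{lemma}\label{l:decay}
Let $v\in\Cs$ satisfy $|\delta v(x,y)|\le H|y|^{s-1}$ for all $x$ and $y$. Assume that $\Mp v\ge-E$ and $\Mm v\le E$ in $B_R(x_0)$, for a constant $E\geq 0$. Then
\[
|\delta v(x_0,y)|\le C\Big(\frac{|y|}R\Big)^{\sigma-1+\bar\alpha}\big(HR^{s-1}+ER^\sigma\big)\qquad\text{for }|y|\le R/2 .
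\]
\end{lemma}

\begin{proof}
By scaling we may take $x_0=0$ and $R=1$. Let $w=\zeta(v-\ell)$ be the function of Lemma \ref{l:cutoff}. Since $\zeta$ is supported in $B_1$, we have $\inf_{L\in\Lst}|Lw|\le E+CH$ everywhere. For $|x|\ge2$ we choose $L=\Lambda\bar L$ instead. As $|w|\le CH$ and $w=0$ outside $B_1$, we get $|Lw(x)|\le CH|x|^{-3}$ there.

Theorem \ref{t:Lp}, with $1-2/p=\bar\alpha$, now gives $\|\bar Lw\|_{L^p}\le C(H+E)$. For $|y|\le1/2$ we have $\delta v(0,y)=\delta w(0,y)$, and the result follows from Lemma \ref{l:calculus}(d).
\end{proof}

\section{A priori estimates}\label{s:apriori}

We cannot differentiate the equation, because the coefficients and the values of $u$ far away are only H\"older continuous. Instead, we apply Lemma \ref{l:decay} to $D_hu$ in a ball whose radius is a large multiple of $|h|$.

\begin{thm}\label{t:apriori}
There is an $\eta>0$, depending only on $\lambda$, $\Lambda$ and $\alpha$, with the following property. Let $\I$ satisfy Assumption \ref{a:main}, and let $u\in\Cs$ satisfy $\I(u,x)=0$ at every point of an open set $\Omega$. Let $d(x)=\min(1,\dist(x,\R^2\setminus\Omega))$. Then
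\[
d(x)^s|D_h^3u(x)|\le C\big(\norm{u}_{C^\alpha}+N\big)|h|^s\qquad\text{for all }x\in\Omega,\ h\in\R^2,
\]
where $C$ depends only on $\lambda$, $\Lambda$, $\alpha$ and $A$.
\end{thm}

\begin{proof}
We normalize so that $\norm{u}_{C^\alpha}+N\le1$. In this proof $C$ depends only on $\lambda$, $\Lambda$ and $\alpha$, while $C'$ may also depend on $A$, on $\eta$ and on a parameter $\Theta\ge2$ to be chosen below. Let
\[
K=\sup_{x\in\Omega,\ h\ne0}d(x)^s\frac{|D_h^3u(x)|}{|h|^s}.
\]
This number is finite because $u\in\Cs$.

Fix $x_0\in\Omega$, and let $r=d(x_0)/2$ and $\tilde u=u(x_0+r\,\cdot)$. Then $\norm{\tilde u}_{C^\alpha}\le1$, and $[\tilde u]_{s;B_1}\le K$ because $d\geq r$ in $B_r(x_0)$. We keep the notation $L_{ij}^x$, $f_{ij}$ for the coefficients of the rescaled equation. By Lemma \ref{l:calculus}(a), the function $U=\zeta\tilde u$ satisfies $\norm{U}_{\Cs}\le C(K+1)$. It solves
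\begin{equation}\label{e:U}
\inf_i\sup_j\big(L_{ij}^xU(x)+g_{ij}(x)\big)=0\quad\text{in }B_{1/4},\qquad g_{ij}(x)=f_{ij}(x)+L_{ij}^x(\tilde u-U)(x).
\end{equation}
For $x\in B_{1/4}$, the increment $\delta(\tilde u-U)(x,y)$ vanishes if $|y|<1/4$, and for every $y$ its $C^\alpha$ norm in $x$ is at most $C$. Therefore $[g_{ij}]_{C^\alpha(B_{1/4})}\le C'$.

Let $|h|\le1/(8\Theta+8)$, $v=D_hU$ and $x\in B_{1/8}$. Given $i$ and $j$, let $L\in\Lst$ be within distance $\eta$ of $L_{ij}^x$. We write
\[
L_{ij}^{x+h}U(x+h)-L_{ij}^xU(x)=Lv(x)+(L_{ij}^x-L)D_hU(x)+(L_{ij}^{x+h}-L_{ij}^x)U(x+h).
\]
By Lemma \ref{l:calculus}(c), the last two terms are bounded by $C\eta\norm{U}_{\Cs}|h|^\alpha$ and by $A(\eps\norm{U}_{\Cs}+C_\eps)|h|^\alpha$. We take $\eps=\eta/(1+A)$. If two families of numbers have the same finite $\inf\sup$, their difference has nonnegative supremum and nonpositive infimum. So, comparing \eqref{e:U} at $x+h$ and at $x$, we get
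\[
\Mp v\ge-E\quad\text{and}\quad\Mm v\le E\quad\text{in }B_{1/8},\qquad E=(C\eta K+C')|h|^\alpha .
\]

By Lemma \ref{l:calculus}(b), we can apply Lemma \ref{l:decay} to $v$ with $H=C(K+1)|h|$. We do it in the ball of center $h$ and radius $R=\Theta|h|$, which is contained in $B_{1/8}$. Since $D_h^3\tilde u(0)=D_h^3U(0)=\delta v(h,h)$, we obtain
\[
|D_h^3\tilde u(0)|\le C\Big(\Theta^{\alpha-\bar\alpha}(K+1)+\Theta^{1-\bar\alpha}(\eta K+C')\Big)|h|^s .
\]
For $|h|>1/(8\Theta+8)$ we simply have $|D_h^3\tilde u(0)|\le8\le C'|h|^s$. Scaling back and taking the supremum in $x_0$ and $h$,
\[
K\le C\big(\Theta^{\alpha-\bar\alpha}+\Theta\eta\big)K+C' .
\]
We choose first $\Theta$ large and then $\eta$ small, so that the coefficient of $K$ on the right is at most $1/2$.
\end{proof}

From now on $\eta$ is the constant of Theorem \ref{t:apriori}.

\begin{cor}\label{c:global}
Let $\I$ satisfy Assumption \ref{a:main} and let $c\in C^\alpha(\R^2)$. If $w\in\Cs$ solves $\I(w,x)=c(x)w(x)$ in $\R^2$, then $\norm{w}_{\Cs}\le C(\norm{w}_{L^\infty}+N)$, where $C$ depends also on $A$ and on a bound for $\norm{c}_{C^\alpha}$.
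\end{cor}

\begin{proof}
We absorb $cw$ into $f_{ij}$ and apply Theorem \ref{t:apriori} with $\Omega=\R^2$. This gives $\norm{w}_{\Cs}\le C(\norm{w}_{C^\alpha}+N)$. Then we use the interpolation inequality in Lemma \ref{l:calculus}(c).
\end{proof}

\section{Approximation results}\label{s:approx}

The goal of this section is Lemma \ref{l:approximation}, which approximates a viscosity solution $u$ by functions to which Theorem \ref{t:apriori} applies. We obtain them by solving an equation in the whole plane, with a penalization that keeps them close to $u$ outside $B_1$. In this way we do not need any boundary regularity. Throughout the section, $\I$ satisfies Assumption \ref{a:main} and the constants may depend on $A$.

We use the maximum principle in the following form.

\begin{lemma}\label{l:max}
Let $z\in\Cs$, $0<r\le1$, and $z(x_0)>\sup z-\eps$. There is a point $x_1\in B_r(x_0)$ such that $z(x_1)\ge z(x_0)$ and $Lz(x_1)\le C\eps r^{-\sigma}\norm{L}_\sigma$ for every $L$ given by a nonnegative measure.
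\end{lemma}

\begin{proof}
The function $z+\eps\zeta((\cdot-x_0)/r)$ is larger than $\sup z$ at $x_0$. So it attains its global maximum at some $x_1\in B_r(x_0)$. There we have $z(x_1)\ge z(x_0)$ and $\delta z(x_1,y)\le C\eps\min(1,|y|^2/r^2)$.
\end{proof}

\begin{lemma}\label{l:existence}
If $c\in C^\alpha(\R^2)$ and $c\ge1$, then the equation $\I(w,x)=c(x)w(x)$ in $\R^2$ has a solution $w\in\Cs$.
\end{lemma}

\begin{proof}
We use the method of continuity. For $t\in[0,1]$ we define $J_t:\Cs\to C^\alpha(\R^2)$ by
\[
J_tw=t\big(\I(w,\cdot)-cw\big)+(1-t)\big(\Lambda\bar Lw-w\big).
\]
Since $\Lst$ is convex, $t\I+(1-t)\Lambda\bar L$ has the form \eqref{e:I} and satisfies Assumption \ref{a:main}. The coefficient of $-w$ is at least one. Applying Lemma \ref{l:max} to $\pm(w-w')$ and to $\pm w$, with $r=1$ and $\eps\to0$, we see that $J_t$ is injective and that $\norm{w}_{L^\infty}\le\norm{J_tw}_{L^\infty}+N$. By Corollary \ref{c:global} and Lemma \ref{l:calculus}(c), there is a constant $C_1$, independent of $t$, such that
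\[
\norm{w}_{\Cs}\le C_1\big(\norm{J_tw}_{C^\alpha}+N\big),\qquad\norm{J_1w-J_0w}_{C^\alpha}\le C_1\big(\norm{w}_{\Cs}+N\big).
\]

The map $J_0$ is onto. This is the classical fact that the resolvent of $(-\Delta)^{\sigma/2}$ maps $C^\alpha$ into $\mathcal C^{\sigma+\alpha}$. Assume that $J_t$ is onto, and let $t'\in[0,1]$ with $|t'-t|\le1/(2C_1^2)$. Given $g\in C^\alpha(\R^2)$, we define
\[
\Phi(z)=J_t^{-1}\big(g-(t'-t)(J_1z-J_0z)\big).
\]
Then $\norm{\Phi(z)}_{\Cs}\le C_1(\norm{g}_{C^\alpha}+N)+\frac12(\norm{z}_{\Cs}+N)$. So $\Phi$ maps a large closed ball of $\Cs$ into itself.

This ball is convex, and it is compact for locally uniform convergence. If $z_k\to z$ in that sense, Remark \ref{r:convergence} shows that every limit point of $\Phi(z_k)$ solves the equation that defines $\Phi(z)$. Since $J_t$ is injective, $\Phi$ is continuous. By the Schauder--Tychonoff theorem it has a fixed point $w$, and $J_{t'}w=g$. After finitely many steps we find that $J_1$ is onto.
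\end{proof}

\begin{lemma}\label{l:approximation}
Let $u\in C^\alpha(\R^2)$ be a viscosity solution of $\I(u,x)=0$ in $B_1$, with $\norm{u}_{C^\alpha}+N\le1$. For every $r\in(0,1/8)$ there are functions $w,z\in\Cs$ such that
\begin{gather*}
\I(w,x)=z(x)\quad\text{in }B_{3/4},\\
\norm{w-u}_{L^\infty}+\norm{z}_{L^\infty}\le Cr^\alpha,\qquad\norm{w}_{C^\alpha}+\norm{z}_{C^\alpha}\le C,
\end{gather*}
where $C$ does not depend on $r$.
\end{lemma}

\begin{proof}
Let $u_r$ be the mollification of $u$ at scale $r$. Then $|u_r-u|\le r^\alpha$ and $\norm{u_r}_{C^\alpha}\le1$. We also have $|D_h^3u_r|\le C\min(|h|^\alpha,r^{\alpha-3}|h|^3)$ and
\[
|\delta u_r(x,y)|\le C\min\big(r^{\alpha-2}|y|^2,|y|^\alpha,1\big)\le C\sum_\rho\rho^\alpha\min\big(1,|y|^2/\rho^2\big),
\]
where the sum is over $\rho=2^kr\le1$ with $k\ge0$. It follows that
\begin{equation}\label{e:ur}
\norm{u_r}_{\Cs}\le Cr^{-\sigma}\qquad\text{and}\qquad|\I(u_r,x)|\le Cr^{\alpha-\sigma}.
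\end{equation}

Let $0\le\psi\le1$ be a fixed smooth function that vanishes in $B_{3/4}$ and equals one outside $B_{7/8}$. The operator $z\mapsto\I(u_r+z,x)$ has the form \eqref{e:I}, with free terms $f_{ij}(x)+L_{ij}^xu_r(x)$. By \eqref{e:ur} and Lemma \ref{l:calculus}(c), their $C^\alpha$ seminorms are at most $Cr^{-\sigma}$. Lemma \ref{l:existence} gives a function $z\in\Cs$ such that $w=u_r+z$ solves
\begin{equation}\label{e:penalized}
\I(w,x)=\big(1+r^{-\sigma}\psi(x)\big)z(x)\qquad\text{in }\R^2 .
\end{equation}

We claim that $m=\sup(w-u)\le Cr^\alpha$. Suppose first that $m$ is larger than the supremum of $w-u$ outside $B_1$. Let $w_\eps$ be the mollification of $w$. For small $\eps$, the function $w_\eps-u$ attains its global maximum at some $x_\eps\in B_1$. Since $u$ is a viscosity solution, $\I(w_\eps,x_\eps)\le0$. By Remark \ref{r:convergence} and \eqref{e:penalized}, $\limsup_{\eps\to0}z(x_\eps)\le0$. Since $(w-u)(x_\eps)\to m$, we get $m\le r^\alpha$.

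In the other case there is a point $x_0\notin B_1$ where $w-u>m-r^\alpha$. Then $z(x_0)>m-2r^\alpha\geq\sup z-3r^\alpha$. Let $x_1\in B_r(x_0)$ be the point given by Lemma \ref{l:max}. We have $\psi(x_1)=1$, so
\[
(1+r^{-\sigma})z(x_1)\le\I(u_r,x_1)+\sup_{i,j}L_{ij}^{x_1}z(x_1)\le Cr^{\alpha-\sigma}.
\]
Thus $z(x_0)\le z(x_1)\le Cr^\alpha$, and the claim follows. The same argument bounds $w-u$ from below. This proves the $L^\infty$ estimates.

For the H\"older estimates we consider $\tilde z(x)=r^{-\alpha}z(rx)$. It solves a rescaled version of \eqref{e:penalized}, with right hand side $(r^\sigma+\psi(rx))\tilde z(x)$. The free terms are now evaluated at $rx$ and multiplied by $r^{\sigma-\alpha}$, so their $C^\alpha$ seminorms are at most $C$. Together with \eqref{e:ur}, this shows that the rescaled operator satisfies Assumption \ref{a:main} with $C$ in place of $N$. Since $|\tilde z|\le C$, Corollary \ref{c:global} gives $\norm{\tilde z}_{\Cs}\le C$. In particular $[z]_{C^\alpha}=[\tilde z]_{C^\alpha}\le C$.
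\end{proof}

\section{$C^{\sigma+\alpha}$ regularity for viscosity solutions}\label{s:main}

We can now prove the main theorem.

\begin{thm}\label{t:main}
Let $1\le\sigma<2$ and $0<\alpha<c_0\lambda/\Lambda$, where $c_0$ is the absolute constant of Theorem \ref{t:Lp}. There is an $\eta>0$, depending only on $\lambda$, $\Lambda$ and $\alpha$, with the following property.

Let $\I$ be an operator of the form \eqref{e:I} that satisfies Assumption \ref{a:main}, and let $u\in C^\alpha(\R^2)$ be a viscosity solution of $\I(u,x)=0$ in $B_1\subset\R^2$. Then
\[
[u]_{\sigma+\alpha;B_{1/2}}\le C\big(\norm{u}_{C^\alpha(\R^2)}+N\big).
\]
At every point of $B_{1/2}$, the integrals in \eqref{e:I} converge absolutely and the equation holds in the classical sense. The constant $C$ depends only on $\lambda$, $\Lambda$, $\alpha$ and $A$. In particular, it is independent of $\sigma$.
\end{thm}

\begin{proof}
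We normalize so that $\norm{u}_{C^\alpha}+N\le1$. Let $w^r$ and $z^r$ be the functions of Lemma \ref{l:approximation}. We apply Theorem \ref{t:apriori} to $w^r$ in $\Omega=B_{3/4}$, with free terms $f_{ij}-z^r$. We get $[w^r]_{s;B_{5/8}}\le C$, uniformly in $r$. Since $w^r\to u$ uniformly as $r\to0$, the same bound holds for $u$.

Given $x\in B_{1/2}$, let $\chi=\zeta(8(\cdot-x))$. By Lemma \ref{l:calculus}(a), rescaled, $\chi u\in\Cs$, so the integrals converge absolutely at $x$. The functions $\chi(w^r-u)$ are bounded in $\Cs$ and tend to zero uniformly. The functions $(1-\chi)(w^r-u)$ vanish in $B_{1/16}(x)$ and also tend to zero uniformly. By Lemma \ref{l:calculus}(c),
\[
\I(u,x)=\lim_{r\to0}\I(w^r,x)=\lim_{r\to0}z^r(x)=0 .\qedhere
\]
\end{proof}

\begin{remark}
For singular measures, the norm of $u$ in $C^\alpha(\R^2)$ cannot be replaced by its norm in $L^\infty(\R^2)$. This is already the case for linear translation invariant equations \cite{RS2}. For regular kernels it can, as we show next.
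\end{remark}

\section{Applications and a counterexample}\label{s:applications}

\subsection{Kernels with a limit at the origin}

We go back to equation \eqref{e:model}. The next theorem should be compared with the $C^{1,\alpha}$ estimate in \cite[Theorem 6.3]{CS2}. Condition \eqref{e:limit} holds trivially when the kernels are homogeneous.

\begin{thm}\label{t:kernels}
Let $n=2$, $1\le\sigma<2$ and $0<\alpha<c_0\lambda/(2\Lambda)$. Assume that $f_{ij}$ satisfies the third condition in Assumption \ref{a:main}, and that
\[
\lambda\le a_{ij}\le\Lambda,\qquad|\nabla_ya_{ij}(x,y)|\le\frac A{|y|},\qquad|a_{ij}(x,y)-a_{ij}(x',y)|\le A|x-x'|^\alpha .
\]
Assume also that, for some functions $a_{ij}^0$ and a bounded modulus of continuity $\omega$,
\begin{equation}\label{e:limit}
|a_{ij}(x,t\theta)-a_{ij}^0(x,\theta)|\le\omega(t)\qquad\text{for all }\theta\in S^1,\ t>0 .
\end{equation}
Then every bounded viscosity solution of \eqref{e:model} in $B_1$ is classical, and
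\[
[u]_{\sigma+\alpha;B_{1/2}}\le C\big(\norm{u}_{L^\infty(\R^2)}+N\big),
\]
where $C$ depends only on $\lambda$, $\Lambda$, $\alpha$, $A$ and $\omega$.
\end{thm}

\begin{proof}
We normalize so that $\norm{u}_{L^\infty}+N\le1$. The measures $a_{ij}^0(x,\theta)\dd\theta$ satisfy Definition \ref{d:stable} with constants $\pi\lambda$ and $2\pi\Lambda$. After we rescale a ball of radius $r$ to unit size, the distance from $L_{ij}^x$ to the corresponding stable operator is at most
\[
2\pi\Big(\omega(r)+\int_1^\infty\omega(rt)\,t^{-2}\dd t\Big).
\]
This tends to zero with $r$. So Assumption \ref{a:main} holds, with any prescribed $\eta$, at all sufficiently small scales.

The H\"older estimate \cite[Theorem 2.6]{CS2} applies to any equation \eqref{e:model} with $\lambda\le a_{ij}\le\Lambda$. It bounds $u$ in $C^{\alpha_1}_{\rm loc}(B_1)$ for some $\alpha_1\in(0,\alpha]$, uniformly in $\sigma\in[1,2)$. Let $B$ be a closed ball in $B_1$, and let $\chi\in C_c^\infty(B_1)$ be equal to one near $B$. For $x\in B$,
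\[
L_{ij}^x\big((1-\chi)u\big)(x)=2(2-\sigma)\int(1-\chi(y))\,u(y)\,\frac{a_{ij}(x,y-x)}{|y-x|^{2+\sigma}}\dd y .
\]
These functions are uniformly bounded in $C^\alpha(B)$. Adding them to $f_{ij}$, we see that $\chi u\in C^{\alpha_1}(\R^2)$ solves an equation of the same type in the interior of $B$.

We apply Theorem \ref{t:main} with exponent $\alpha_1$ in small balls. Since $B$ is arbitrary, we obtain a bound for $u$ in $C^1_{\rm loc}(B_1)$. Then we repeat the argument with $\alpha$ in place of $\alpha_1$.
\end{proof}

\begin{cor}
Under the assumptions of Theorem \ref{t:kernels}, let $u$ and $v$ be bounded continuous functions on $\R^2$ that are viscosity solutions of \eqref{e:model} in a bounded open set $\Omega$. If $u=v$ outside $\Omega$, then $u=v$.
\end{cor}

\begin{proof}
Both solutions are classical. At a positive maximum $x$ of $u-v$, the lower bound on the kernels would give $0=\I(u,x)-\I(v,x)\le\sup_{i,j}L_{ij}^x(u-v)(x)<0$. The same applies to $v-u$.
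\end{proof}

\subsection{Smooth nonlinear equations. Smooth solutions}

\begin{thm}\label{t:smooth}
Let $1\le\sigma<2$, and let $L_1,\dots,L_m$ be stable operators of order $\sigma$ in $\R^2$ whose measures have smooth positive densities on $S^1$. Let $G\in C^\infty(\R^m)$ satisfy $0<\lambda\le\partial_lG\le\Lambda$ for every $l$, and let $f\in C^\infty(B_1)$. Then every bounded viscosity solution of
\[
G(L_1u,\dots,L_mu)=f\qquad\text{in }B_1
\]
belongs to $C^\infty(B_1)$.
\end{thm}

\begin{proof}
We have $G(q)=\inf_i\sup_j\big(j\cdot(q-i)+G(i)\big)$, with $i\in\R^m$ and $j\in[\lambda,\Lambda]^m$. So Theorem \ref{t:kernels} applies for some $\alpha>0$. The solution is classical and belongs locally to $\Cs$.

Assume that the derivatives of $u$ up to order $k\ge0$ belong locally to $\Cs$. We take $B$ and $\chi$ as in the proof of Theorem \ref{t:kernels}. Near $B$, the functions $L_l((1-\chi)u)$ are smooth, and therefore $L_lu$ is $C^{k,\alpha}$. For small $h$, the quotient $V=D_h(\chi u)/|h|$ solves a linear equation
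\[
\sum_lb_l(x)L_lV=g\qquad\text{in }B.
\]
The coefficients $b_l\in[\lambda,\Lambda]$ are averages of $\partial_lG$ along segments. Both $b_l$ and $g$ are bounded in $C^{k,\alpha}(B)$, uniformly in $h$.

The derivatives of $V$ of order less than $k$ are uniformly bounded in $\Cs$. Hence each derivative of $V$ of order $k$ solves the same equation with a right hand side that is uniformly bounded in $C^\alpha(B)$. That derivative is also uniformly bounded in $C^\alpha(\R^2)$, by Lemma \ref{l:calculus}(b). We apply Theorem \ref{t:apriori} to it and let $h\to0$. We find that the derivatives of $u$ of order $k+1$ belong locally to $\Cs$, which completes the induction.
\end{proof}

\subsection{Singular solutions in dimension eight}\label{s:example}

Finally, we show that the restriction on the dimension cannot be dropped. As in \cite{NV1,NV2}, the solution is a cubic form divided by a power of $|x|$, and we build the equation after comparing the ``Hessians'' at pairs of points. The cubic is the Hermitian version of the Cartan cubic used in \cite{NTV}. In this subsection, solutions and test functions are allowed to grow like $|x|^\beta$ with $\beta<\sigma$.

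\begin{thm}\label{t:example}
Let $n\ge8$ and $1<\beta<\sigma<2$. There are stable operators $L_1,\dots,L_m$ of order $\sigma$ in $\R^n$, with smooth positive even densities on $S^{n-1}$, and constants $f_{ij}$, with the following properties. The operator $\I u=\inf_i\max_j(L_ju+f_{ij})$ satisfies $\I0=0$, and the equation $\I u=0$ in $\R^n$ has a nonzero viscosity solution that is positively homogeneous of degree $\beta$. This solution is not $C^{\beta'}$ near the origin for any $\beta'>\beta$.
\end{thm}

Let $V$ be the eight dimensional real space of $3\times3$ Hermitian matrices with trace zero, with the inner product $\tr(XY)$. We define $P(X)=\tr(X^3)/|X|^2$ and $P(0)=0$.

\begin{lemma}\label{l:cubic}
If $X,Y\in V$ and $e_1\le0$ is the smallest eigenvalue of $X-Y$, then $P(X)-P(Y)\le\frac32|e_1|$.
\end{lemma}

\begin{proof}
Let $E=X-Y$. Since $P$ is homogeneous of degree one, it is enough to bound its derivative in the direction $E$ at a point $Z$ with $|Z|=1$. This derivative is $\tr\big(E(3Z^2-2\tr(Z^3)Z)\big)$.

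By the Cayley--Hamilton theorem, $Z^3=\frac12Z+\frac13\tr(Z^3)\,\mathrm{Id}$. Multiplying by $Z$, we find that $\tr(Z^4)=\frac12$ and
\[
3Z^2-2\tr(Z^3)Z=6Z^2-6Z^4=\tfrac32(\mathrm{Id}-W),\qquad W=(\mathrm{Id}-2Z^2)^2 .
\]
The matrix $W$ is nonnegative and has trace $3-4+2=1$. So the derivative equals $-\frac32\tr(EW)$, which is at most $\frac32|e_1|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
Let $u(x)=\tr(x^3)|x|^{\beta-3}$ for $x\in V$. We regard it as a function on $\R^n=V\times\R^{n-8}$ that does not depend on the last $n-8$ variables.

The map $x\mapsto X=|x|^{\beta-\sigma-1}x$ is a diffeomorphism of $V\setminus\{0\}$. We define $H(X)\in C(S^{n-1})$ by
\[
H(X)(\theta)=\ds u(x),\qquad H(0)=0.
\]
The integrals converge because $\beta<\sigma$. With this parametrization, $H$ is positively homogeneous of degree one. The gradient of $u$ is continuous, grows like $|x|^{\beta-1}$, and is smooth where $x\ne0$. Therefore $H$ is a $C^1$ map from $V\setminus\{0\}$ to $C(S^{n-1})$.

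We compute $H(X)(\theta)$ for a unit vector $\theta\in V$ orthogonal to $X$. If $|x|=1$ and $q=(3-\beta)/2$, then
\[
\delta u(x,t\theta)=2\big(\tr(x^3)+3t^2\tr(x\theta^2)\big)(1+t^2)^{-q}-2\tr(x^3).
\]
By homogeneity, for every $X\in V$ and every such $\theta$,
\begin{equation}\label{e:H}
H(X)(\theta)=2(2-\sigma)\big(3\gamma_1\tr(X\theta^2)-\gamma_0P(X)\big),
\end{equation}
where
\[
\gamma_1=\int_0^\infty\frac{t^2}{(1+t^2)^q}\,\frac{\mathrm dt}{t^{1+\sigma}},\qquad\gamma_0=\int_0^\infty\frac{(1+t^2)^q-1}{(1+t^2)^q}\,\frac{\mathrm dt}{t^{1+\sigma}}.
\]
Since $0<q<1$, we have $0<\gamma_0<\gamma_1<\infty$.

Given $X\ne Y$, we choose an orthonormal basis of $\mathbb C^3$ in which $E=X-Y$ is diagonal, with entries $e_1\le e_2\le e_3$. The matrices in $V$ whose only nonzero entries are in the positions $(2,3)$ and $(3,2)$ form a real plane orthogonal to $E$. We pick a unit vector $\theta$ in this plane that is orthogonal to $X$. Then it is also orthogonal to $Y$. We have $\theta^2=\frac12\,\mathrm{diag}(0,1,1)$, so $3\tr(E\theta^2)=\frac32(e_2+e_3)=\frac32|e_1|$. From \eqref{e:H} and Lemma \ref{l:cubic},
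\begin{equation}\label{e:sign}
\big(H(X)-H(Y)\big)(\theta)\ge3(2-\sigma)(\gamma_1-\gamma_0)|e_1|\ge c\,|X-Y|,
\end{equation}
with $c>0$ independent of $X$ and $Y$.

Each quotient $(H(X)-H(Y))/|X-Y|$ is an average of derivatives $DH(Z)E'$ with $|Z|=|E'|=1$, and these form a compact subset of $C(S^{n-1})$. So the quotients are a bounded equicontinuous family of even functions of $\theta$. We take a fine finite net $\theta_1,\dots,\theta_m$ in $S^{n-1}$. For each $j$, we take a smooth positive even probability density that is concentrated near $\pm\theta_j$, and we call $L_j$ the corresponding stable operator. If the net is fine enough and the densities are concentrated enough, \eqref{e:sign} implies
\[
\max_j\big(L_ju(x)-L_ju(x')\big)\ge0\qquad\text{and}\qquad\max_j\big(-L_ju(x')\big)\ge0
\]
for all $x,x'\in V\setminus\{0\}$. The second inequality corresponds to $X=0$. We define
\[
\I w=\inf_{x'\in V\setminus\{0\}}\ \max_j\big(L_jw-L_ju(x')\big).
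\]
Then $\I0=0$, since $L_ju(x')\to0$ as $|x'|\to\infty$. Taking $x'=x$ we see that $\I u=0$ classically where $x\ne0$. At a point with $x=0$, no $C^2$ function touches $u$ from above or from below, because $\nabla u=0$ there and $u$ takes values of both signs of size $|x|^\beta\gg|x|^2$ nearby. Thus $u$ is a viscosity solution in $\R^n$.
\end{proof}

The growth of $u$ plays no role in the singularity. Cutting it off as in the proof of Theorem \ref{t:kernels}, we get a compactly supported solution in $B_1$ of an equation with the same kernels and uniformly smooth terms $f_{ij}$.

\section*{Appendix}

Here we prove the two lemmas of section \ref{s:prelim}. Let $\rho$ be a smooth even probability density supported in $B_{1/24}$, and let $\rho_k=4^k\rho(2^k\cdot)$. All the geometric series below are summed uniformly in $\sigma$, because $1+\alpha\le s\le17/8$.

\begin{proof}[Proof of Lemma \ref{l:calculus}]
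We define a smooth kernel $\phi_k$, with integral one and support in $B_{2^{-k}/8}$, by
\[
\phi_k*u(x)=\int\big(3u(x+y)-3u(x+2y)+u(x+3y)\big)\rho_k(y)\dd y=u(x)+\int D_y^3u(x)\rho_k(y)\dd y .
\]
Then $|\phi_k*u-u|\le2^{-ks}[u]_{s;\Omega}$ in $\Omega$. Let $u_0=\phi_0*\phi_0*u$ and, for $k\ge1$,
\[
u_k=\phi_k*\phi_k*u-\phi_{k-1}*\phi_{k-1}*u=(\phi_k+\phi_{k-1})*(\phi_k*u-\phi_{k-1}*u).
\]
If $u\in\Cs$, then $u=\sum_{k\ge0}u_k$ and
\begin{equation}\label{e:pieces}\tag{A.1}
|D^lu_k|\le C2^{kl}\min\big(2^{-ks}\norm{u}_{\Cs},\norm{u}_{L^\infty}\big)\qquad\text{for }0\le l\le3 .
\end{equation}

(a) The bound \eqref{e:pieces} holds in $B_{3/4}$ with $M=\norm{u}_{L^\infty}+[u]_{s;B_1}$ in place of $\norm{u}_{\Cs}$. So it holds in $\R^2$ for $\zeta u_k$, and
\[
|D_h^3(\zeta u)|\le CM\sum_k2^{-ks}\min(1,2^k|h|)^3\le CM|h|^s .
\]

(b) Let $\norm{u}_{\Cs}=1$. We add over $k$ the bounds $|\nabla u_k|\le C2^{-k\alpha}$ and
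\[
|D_h\nabla u_k|\le C2^{-k\alpha}\min(1,2^k|h|),\qquad|\delta(D_hu_k)(x,y)|\le C|h|\,2^{k(1-s)}\min(1,2^k|y|)^2 .
\]

(c) For any $C^2$ function $v$, the definition of $\norm{L}_\sigma$ with $r=2^{-k}$ gives
\[
\int|\delta v(x,y)|\dd|\nu|(y)\le C2^{k\sigma}\big(\norm{v}_{L^\infty}+4^{-k}\|D^2v\|_{L^\infty}\big).
\]
We apply this to $u_k$ and $\nabla u_k$, and get $|Lu_k|\le C2^{-k\alpha}\norm{u}_{\Cs}$ and $|\nabla Lu_k|\le C2^{k(1-\alpha)}\norm{u}_{\Cs}$. Adding over $k$ we obtain the absolute convergence and the first inequality. For the second one, we use the bound by $\norm{u}_{L^\infty}$ in \eqref{e:pieces} for $k\le k_0$, and the bound by $\norm{u}_{\Cs}$ for $k>k_0$, with $k_0$ large.

(d) Let $w=\sum_{k\in\mathbb Z}w_k$ be the Littlewood--Paley decomposition of $w$, and let $\gamma=\sigma-2/p$. Each $w_k$ is the convolution of $\bar Lw$ with $2^{k(2-\sigma)}\Psi_\sigma(2^k\cdot)$, where the functions $\Psi_\sigma$ form a bounded set in the Schwartz class. By H\"older's inequality, $|D^lw_k|\le C2^{k(l-\gamma)}\|\bar Lw\|_{L^p}$ for $l\le2$. Since $\gamma\in[1-2/p,2-2/p]\subset(0,2)$, we have $\sum_k2^{-k\gamma}\min(1,2^k|y|)^2\le C_p|y|^\gamma$, which gives the result.
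\end{proof}

\begin{proof}[Proof of Lemma \ref{l:cutoff}]
We may assume that $H=1$. Let $v_k=\rho_k*v$. Since $\rho$ is even,
\[
v_k(x)-v(x)=\frac12\int\delta v(x,y)\rho_k(y)\dd y,\qquad D^2v_k(x)=\frac12\int\delta v(x,y)D^2\rho_k(y)\dd y .
\]
So $|v_k-v|\le C2^{k(1-s)}$ and $|D^2v_k|\le C2^{k(3-s)}$. By interpolation, $|\nabla(v_k-v_{k-1})|\le C2^{k(2-s)}$.

Let $\ell$ be the first order Taylor polynomial of $v_0$ at the origin, and let
\[
z=v-\ell=(v_0-\ell)+\sum_{k\ge1}(v_k-v_{k-1}).
\]
Then $|z|\le C$ in $B_3$, so $|w|\le C$. For $x\in B_2$ and $|y|\le1$ we have
\[
|z(x+y)-z(x)|\le C\sum_{k\ge0}2^{k(1-s)}\min(1,2^k|y|).
\]

We must integrate $\Gamma(x,y)=\delta w(x,y)-\zeta(x)\delta v(x,y)$ along a ray. For $|y|\ge1$ we have $|\Gamma|\le C|y|^{s-1}$. This part contributes at most $C\int_1^\infty t^{\alpha-2}\dd t\le C$. For $|y|\le1$ we use that $\delta v=\delta z$ to write
\[
\Gamma(x,y)=z(x)\delta\zeta(x,y)+\sum_\pm\big(\zeta(x\pm y)-\zeta(x)\big)\big(z(x\pm y)-z(x)\big).
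\]
This vanishes unless $x\in B_2$. Its contribution is at most
\[
C\sum_{k\ge0}2^{k(1-s)}(2-\sigma)\int_0^1\min(1,2^kt)\,t^{-\sigma}\dd t\le C\sum_{k\ge0}2^{k(1-s)}(1+k)2^{k(\sigma-1)}=C\sum_{k\ge0}(1+k)2^{-k\alpha},
\]
which is finite.
\end{proof}

\end{document}
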